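\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ho}{H}

\begin{document}

\title{On Berger's conjecture and filtered symplectic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

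\begin{abstract}
Berger conjectured that if all geodesics of a simply connected closed Riemannian manifold are closed, then all prime geodesics have the same length. We prove this for manifolds with the cohomology ring of a complex projective space and for the three-sphere. Together with earlier work on spheres, this settles the conjecture in all dimensions less than eight and in all dimensions not divisible by four.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed simply connected manifold of dimension $n$. A Riemannian or Finsler metric on $M$ is called \emph{Besse} if all of its geodesics are closed, and \emph{Zoll} if in addition all prime geodesics have the same length. The basic examples are the compact rank one symmetric spaces $S^n$, $\C P^m$, $\mathbb{H}P^m$ and $\mathbb{O}P^2$, which are Zoll. By the Bott--Samelson theorem, in the form given in \cite{FLS}, a manifold $M$ with a Besse metric has the integral cohomology ring of one of them.

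Each of these spaces carries non-reversible Finsler metrics which are Besse but not Zoll, namely the Katok metrics with rational parameters \cite{Zi}. This is not expected to happen for Riemannian metrics; see \cite{Be, RW}.

\begin{conjecture*}[Berger]
Every Besse Riemannian metric on a closed simply connected manifold is Zoll.
\end{conjecture*}

Gromoll--Grove \cite{GG} proved the conjecture for $S^2$, and Radeschi--Wilking \cite{RW} proved it for topological spheres of dimension at least four. For partial results on $S^3$ see \cite{Ol}. To our knowledge, all other cases have remained open. Our first result treats the complex projective spaces.

\begin{TheoremA}\label{thm: A}
Let $M$ be a closed simply connected manifold with the integral cohomology ring of $\C P^m$, $m\geq 2$. Then every Besse Riemannian metric on $M$, and more generally every reversible Besse Finsler metric, is Zoll.
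\end{TheoremA}

Reversibility enters only in the last step of the proof. The main work is the following result, which says that the shortest closed geodesics of any Besse Finsler metric look like those of a Katok metric.

\begin{TheoremA}\label{thm: B}
Let $M$ be as in Theorem \ref{thm: A}, equipped with a Besse Finsler metric which is not Zoll. Then the manifold of shortest oriented closed geodesics has the rational cohomology ring of $\C P^{p-1}\times \C P^{q-1}$ for some $1\leq p,q\leq m+1$.
\end{TheoremA}

The starting point is an idea of Kwon--Oba \cite[Theorem B]{KO}, who study periodic Reeb flows on the boundary of a Liouville domain with vanishing symplectic homology. The vanishing identifies positive symplectic homology with the finite-dimensional homology of the domain, while the periodicity isomorphism of Uebele \cite{Ue} makes the action filtration repeat itself. Comparing the two determines the topology of the Morse--Bott families. We apply this to $T^*M$, whose symplectic homology vanishes after twisting by a local system with holonomy $t\neq 1$ \cite{Ri, AFO}.

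To extract enough information we work equivariantly, with respect to both loop rotation and the geodesic flow. The vanishing then produces a linear differential equation of order $m+1$ in the variable $t$, depending on a parameter, and the periodicity forces this equation to be hypergeometric. Closed geodesics give rise to solutions which are finite sums, and Theorem \ref{thm: B} is read off from the first parameter value at which such a solution exists.

\begin{remark*}
The differential operators acting on equivariant Floer cohomology go back to Givental \cite{Gi}, and a Floer-theoretic construction is due to Seidel \cite{Se18}. The periodicity map is an equivariant Seidel map, or shift operator \cite{Se97, Ir, LJ}. In those works the circle action is defined on the whole symplectic manifold. Here it is an unknown action which exists only on the boundary, so we work in the symplectization as in \cite{Ue}.
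\end{remark*}

In the last part of the paper we treat the remaining sphere.

\begin{TheoremA}\label{thm: C}
Every Besse Riemannian metric on $S^3$ is Zoll.
\end{TheoremA}

For the proof we combine the perfectness theorem of \cite{RW} with a rank count over one period. As in \cite{KO}, this determines the index of the principal orbits. We then compare the result with the characteristic numbers of the space of geodesics. Together with \cite{GG, RW}, Theorems \ref{thm: A} and \ref{thm: C} give the following.

\begin{corollary*}
Berger's conjecture holds unless $M$ has the integral cohomology ring of $\mathbb{H}P^m$, $m\geq2$, or of $\mathbb{O}P^2$. In particular it holds if $n<8$ or if $n$ is not divisible by four.
\end{corollary*}

The two excluded cases are not settled here; our twisting needs a cohomology class of degree two.

\subsection*{Organization of the paper}
Section \ref{sec: Besse} collects facts on Besse geodesic flows. In Section \ref{sec: SH} we set up the equivariant Floer groups, with their periodicity in Proposition \ref{prop: filt} and the consequence of vanishing in Proposition \ref{prop: van}. Theorems \ref{thm: A} and \ref{thm: B} are proved in Section \ref{sec: CP}. Theorem \ref{thm: C} is proved in Section \ref{sec: S3}, which depends only on Section \ref{sec: strata}.

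\section{Besse geodesic flows}\label{sec: Besse}

\subsection{Morse--Bott families}\label{sec: strata}
Let $n\geq3$ and fix a Besse Finsler metric on $M$. The unit cotangent bundle $Y$ is simply connected. Its canonical contact form $\alpha$ satisfies $c_1(\ker\alpha)=0$, and the Reeb flow $\phi$ is the geodesic flow. By \cite{Wa} the flow is periodic, and we rescale so that its minimal period is $1$. Set
\[
Y_\ell:=\{y\in Y\;|\;\phi_\ell(y)=y\},\qquad G_\ell:=Y_\ell/S^1,\qquad \Spec:=\{\ell>0\;|\;Y_\ell\neq\emptyset\},
\]
and $\ell_*:=\min\Spec$. The components of $Y_\ell$ are closed contact submanifolds, and $Y_{\ell+1}=Y_\ell$. The group $\R/\ell_*\Z$ acts freely on $Y_{\ell_*}$, so $G_{\ell_*}$ is a closed manifold; it is the manifold of shortest oriented closed geodesics. The metric is Zoll if and only if $Y_{\ell_*}=Y$.

For a closed orbit let $\mu$ be its lower Conley--Zehnder index. It equals the Morse index of the corresponding geodesic \cite{Du, Lo}, so $\mu\geq0$. Let $N$ be the Maslov index of the loop $d\phi_s|_{\ker\alpha}$, $0\leq s\leq1$. The parity statement below is due to Wilking \cite{Wi}.

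\begin{lemma}\label{lem: index}
Replacing the period $\ell$ of an orbit by $\ell+1$ increases $\mu$ by $2N$, and $N>0$. Moreover $\mu\equiv n-1 \pmod 2$. In particular $\mu\geq1$ if $n$ is even.
\end{lemma}

\begin{proof}
The first assertion is the loop property of the index. Orbits of period $1$ have $0\leq\mu=2N-(n-1)$, so $N>0$. Every linearized return map has finite order, so it splits into $n-1$ plane rotations, and a path of plane rotations has odd lower index.
\end{proof}

Suppose that the metric is reversible. The fiberwise antipodal map $\iota\colon Y\to Y$ then satisfies $\iota^*\alpha=-\alpha$ and $\iota\phi_s=\phi_{-s}\iota$.

\begin{lemma}\label{lem: free}
The involution $\iota$ acts freely on $Y/S^1$.
\end{lemma}

\begin{proof}
If $\iota(y)=\phi_s(y)$, then $\iota$ fixes $\phi_{s/2}(y)$, which is impossible.
\end{proof}

\subsection{A circle bundle over the loop space}\label{sec: bundle}
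From here until the end of Section \ref{sec: CP} we assume that
\[
\Ho^*(M;\Z)=\Z[h]/(h^{m+1}),\qquad n=2m\geq4,
\]
and cohomology is over $\C$ unless stated otherwise. Let $M'\to M$ be the circle bundle with Chern class $h$, and let $Y'\to Y$ be its pullback. Since $\Ho^1(Y;\Z)=0$, the flow $\phi$ lifts to a circle action $\phi'$ on $Y'$ by bundle automorphisms \cite{HY}. We fix a lift and denote the equivariant Chern class by $\eta$. The group $\Ho^2_{S^1}(Y;\Z)$ has basis $\eta,u$, where $u$ is the generator of $\Ho^2(BS^1;\Z)$. In the reversible case $\iota^*h=h$, so there is $\kappa\in\Z$ with
\begin{equation}\label{eq: kappa}
\iota^*u=-u,\qquad \iota^*\eta=\eta+\kappa u.
\end{equation}

The torus $\T=S^1\times S^1$ acts on the free loop space $\Lambda Y$ by
\[
((s,s')\gamma)(\tau)=\phi_{s'}\gamma(\tau-s),
\]
and likewise on $\Lambda Y'$. We write $\Ho^*(B\T)=\C[\hbar,\zeta]$, with $\hbar,\zeta$ dual to $s,s'$. Let $\cQ$ be the quotient of $\Lambda Y'$ by the group of loops $e^{2\pi if}$, where $f\colon S^1\to\R$ has mean zero, and let $\widetilde\Lambda Y:=\cQ/S^1$. Then $\widetilde\Lambda Y\to\Lambda Y$ is an infinite cyclic cover, with deck transformation $t$ given by multiplication with $e^{-2\pi i\tau}$. The map $\cQ\to\widetilde\Lambda Y$ is a $\T$-equivariant circle bundle, and we denote its equivariant Chern class by $x$. Non-equivariantly, $x$ is the pullback of $h$ under evaluation.

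Regard a component $F$ of $Y_\ell$ as the set of loops $\tau\mapsto\phi_{\ell\tau}(y)$, $y\in F$. The map $\phi'_\ell$ has finite order, so it acts on $Y'|_F$ by a constant $e^{2\pi ic_F}$. For each $c\in c_F+\Z$ the loops $\phi'_{\ell\tau}(y')e^{-2\pi ic\tau}$ define a sheet $F_c\subset\widetilde\Lambda Y$ over $F$. The element $(s,s')$ moves $y'$ to $\phi'_{s'-\ell s}(y')e^{2\pi ics}$. Hence the equivariant cohomology of the preimage of $Y_\ell$ is
\begin{equation}\label{eq: level}
\cN_\ell:=\bigoplus_{F}\ \bigoplus_{c\in c_F+\Z}\Ho^*(F/S^1)[\hbar],\qquad \zeta=\ell\hbar+u,\qquad x=c\hbar+\eta.
\end{equation}
The map $t$ sends the summand $c$ to the summand $c+1$. Thus $\cN_\ell$ is free over $L:=\C[t^{\pm1}]$, and
\begin{equation}\label{eq: weyl}
xt=t(x+\hbar).
\end{equation}
We also write $L':=\C[t^{\pm1},(1-t)^{-1}]$.

\section{Equivariant symplectic homology}\label{sec: SH}

We use the cochain complex dual to the symplectic chain complex, so that the differential increases action and degree. For the Borel construction we follow \cite{BO17, LJ}, and for Floer theory in a symplectization we follow \cite{Ue}. Transversality, gluing and orientations are as in these references. We give details on compactness and on the operator $x$.

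\subsection{Floer data}
Fix a small $\epsilon\in(0,\ell_*)$ and a $\phi$-invariant cylindrical almost complex structure $J_0$ on $((0,\infty)\times Y,d(r\alpha))$. For integers $0\leq k<l$, take a convex function $H_0(r)$ with slope $k+\epsilon$ for $r\leq1$, with slope $l+\epsilon$ for large $r$, and with $H_0''>0$ wherever $H_0'\in\Spec$. Its 1-periodic orbits form the Morse--Bott families $Y_\ell$ with $k<\ell\leq l$. Their action $rH_0'-H_0$ increases with $\ell$.

On $E\T=S^\infty\times S^\infty$ consider the function $\sum_j j(|w_j|^2+|w_j'|^2)$. Its critical $\T$-orbits are indexed by the monomials in $\hbar,\zeta$, and its gradient flow commutes with the two coordinate shifts. \emph{Floer data} consist of a family of time-dependent pairs $(H_w,J_w)$, $w\in E\T$, which is $\T$-equivariant and shift-invariant. We require that the pairs agree with $(H_0,J_0)$ away from the levels of $r$ containing the families, that $H_w$ is close to $H_0$, and that near the critical orbits the family is nondegenerate and constant along gradient lines. For degree reasons only a finite-dimensional part of $E\T$ will matter.

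A \emph{trajectory} is a pair $(w,v)$, modulo $\R\times\T$. Here $w$ is a gradient line, and $v$ is a cylinder which connects 1-periodic orbits and solves Floer's equation for $(H_{w(s)},J_{w(s)})$.

\begin{lemma}\label{lem: cpt}
For generic data, a sequence in a $d$-dimensional moduli space of trajectories has a subsequence converging to a trajectory with $j$ breakings and $j'$ additional punctures, where
\[
j+(n-2)j'\leq d.
\]
At the punctures the limit is asymptotic to Reeb orbits at $r=0$. The same holds if, along the sequence, the regions $\{r<\delta\}$ with $\delta\to0$ are replaced by a Liouville filling, or the Hamiltonian is changed there convexly to have smaller slopes.
\end{lemma}

\begin{proof}
The maximum principle bounds $r$ from above. We claim that the two ends of $v$ lie in the same component of $\{r\circ v\geq r_0\}$ for any regular value $r_0\in(\delta,1)$. Otherwise, let $\Sigma$ be the component containing the asymptote $\gamma$ of smaller action. Floer's equation gives $v^*\alpha\leq(k+\epsilon)d\tau$ along the oriented boundary of $\Sigma$, and $\int_{\p\Sigma}d\tau=1$. By Stokes' theorem the energy of $v|_\Sigma$ is at most
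\[
(k+\epsilon)r_0-H_0(r_0)-\mathcal{A}(\gamma),
\]
up to an error which tends to zero with $H_w-H_0$. This number is negative by convexity, which proves the claim.

Hence every circle $\{s\}\times S^1$ meets $\{r\circ v\geq r_0\}$, and the cylinder cannot break at $r=0$. As in \cite[Section 5]{BO09}, the compactness theorem of \cite{BEHWZ} now gives a limit whose top level is a broken trajectory with negative punctures. Its components are regular for generic data. Since $c_1=0$, a puncture at an orbit of lower index $\mu$ decreases the dimension by $\mu+n-3$, which is at least $n-2$ by Lemma \ref{lem: index}.
\end{proof}

Since $n\geq4$, no punctures occur when $d\leq1$. The lemma also applies to continuation trajectories of slow homotopies with fixed slopes.

\subsection{Chain complex}
Let $C(k,l)$ be the free $\C[\hbar,\zeta]$-module generated by the lifts to $\widetilde\Lambda Y$ of the 1-periodic orbits. Counting rigid trajectories defines a $L[\hbar,\zeta]$-linear differential, and we denote the cohomology by $\cM(k,l)$. It is the Floer cohomology of a family over $B\T$, on which $\hbar,\zeta$ act as the generators of $\Ho^*(B\T)$. As such it does not depend on the data or on the model of $E\T$; see \cite{BO17, Hu, LJ}. The maps and homotopies which show this only put additional conditions on $w$, so the dimension count of Lemma \ref{lem: cpt} applies to them.

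To define $x$, choose a $\phi'$-invariant connection form $\vartheta$ on $Y'$. After subtracting a multiple of $\alpha$, we may assume that the orbits of $\phi'$ are horizontal, so that the curvature $\Omega$ vanishes on the Reeb field. Averaging $\vartheta$ over loops gives a $\T$-invariant connection on $\cQ$. Choose a point of $\cQ$ over each generator. Parallel transport in the Borel construction then assigns to each lifted trajectory a phase $\Theta\in S^1$, which is shift-invariant and multiplicative under breaking. We define a $\C[\hbar,\zeta]$-linear map of degree two by
\[
\langle x\gamma,\gamma'\rangle:=\frac1{2\pi}\int d\arg\Theta,
\]
where the integral is over the one-dimensional moduli space from $\gamma$ to $\gamma'$.

\begin{lemma}
The map $x$ is a cochain map.
\end{lemma}

\begin{proof}
The coefficients of the commutator of $x$ with the differential are the total changes of $\arg\Theta$ along the broken boundaries of two-dimensional moduli spaces. If $n\geq6$ these spaces are compact up to breaking, so the total change is zero.

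If $n=4$ there may be further ends. Along them $v_\nu$ converges to one of finitely many unbroken rigid trajectories $v$ with one puncture $(s_0,\tau_0)$. We have $\Theta(v_\nu)=\exp(2\pi i\int_{S^1}g_\nu)$, where the continuous function $g_\nu\colon S^1\to\R$ records parallel transport in $Y'$ along the lines $\R\times\{\tau\}$. For $r<1$ we have $|v_\nu^*\Omega|\leq\mathrm{const}\cdot v_\nu^*d\alpha$, so the energy bound gives a bound on the variation of $g_\nu$. After subtracting integers, $g_\nu$ converges pointwise on the connected set $S^1\setminus\{\tau_0\}$. By dominated convergence, $\Theta(v_\nu)$ tends to a value which depends only on $v$. Cutting off these ends therefore creates boundary circles on which $\Theta$ has degree zero.
\end{proof}

Trivialize $\cQ$ along the rigid trajectories. The integral above then differs by boundary terms from the number of zeros of a section of the associated line bundle over the cylinders in the moduli space. Thus, with the appropriate overall sign, $x$ is chain homotopic to the cap product with the Chern class of $\cQ$.

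\subsection{Action filtration and periodicity}

\begin{proposition}\label{prop: filt}
The modules $\cM(k,l)$ satisfy \eqref{eq: weyl} and have the following properties.
\begin{enumerate}
\item The action filtration is decreasing, and its graded pieces are the modules $\cN_\ell$ with $k<\ell\leq l$, each component being shifted in degree by its index $\mu$. For $k<k'<l$ there is an exact sequence
\[
0\to\cM(k',l)\to\cM(k,l)\to\cM(k,k')\to0.
\]
\item There is an isomorphism $S\colon\cM(k,l)\to\cM(k+1,l+1)$ of degree $2N$ which commutes with $\hbar,t,x$ and satisfies $S\zeta=(\zeta-\hbar)S$.
\item If the metric is reversible, there is a degree-preserving automorphism $\sigma$ of $\cM(k,l)$ which is semilinear with respect to
\[
(\hbar,\zeta,t,x)\mapsto(-\hbar,-\zeta,t^{-1},x+\kappa\zeta).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By the local Morse--Bott computation \cite{Po}, \cite[Appendix B]{KvK}, carried out over $B\T$, the generators near $Y_\ell$ compute the equivariant cohomology of the preimage of $Y_\ell$ in $\widetilde\Lambda Y$, and cap products become cup products. The orientation local system is trivial because the linearized Reeb flow is $J_0$-linear. This gives the modules $\cN_\ell$.

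By \eqref{eq: level}, the element $\zeta-\ell\hbar$ is nilpotent on $\cN_\ell$ and injective on $\cN_{\ell'}$ for $\ell'\neq\ell$. Consequently there are no nonzero $\C[\hbar,\zeta]$-linear maps between iterated extensions of disjoint sets of these modules. In particular all connecting maps of the filtration vanish. For the same reason, two filtered $\C[\hbar,\zeta]$-linear maps agree as soon as they agree on each $\cN_\ell$. This proves \eqref{eq: weyl}, and it shows that continuation maps commute with $x$.

For the exact sequence, take $H_0$ to have slope $k'+\epsilon$ on a long interval. By the maximum principle, trajectories between the lower families stay below the top of this interval. By Lemma \ref{lem: cpt}, trajectories between the upper families in moduli spaces of dimension at most one stay above its bottom. This identifies the quotient complex and the subcomplex.

For (2), consider the map $(\Psi\gamma)(\tau)=\phi_\tau\gamma(\tau)$. It transforms Floer's equation for $(H_0,J_0)$ into that for $(H_0+r,J_0)$, and
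\[
(s,s')\Psi\gamma=\Psi((s,s'-s)\gamma).
\]
It thus identifies the two families up to this automorphism of $\T$, which gives $S$ and its relations with $\hbar,\zeta$. The lift of $\Psi$ defined by $\phi'$ commutes with $t$ and takes the sheet $F_c$ of period $\ell$ to the sheet $F_c$ of period $\ell+1$. So $S$ commutes with $x$ on each $\cN_\ell$, and hence everywhere.

For (3), use the map $\gamma(\tau)\mapsto\iota\gamma(-\tau)$. It transforms Floer's equation for $(H_0,J_0)$ into that for $(H_0,-\iota_*J_0)$, and it inverts $\T$ and $t$. It acts on determinant lines by conjugation, which introduces no $t$-dependent sign since $c_1=0$. Its effect on the Chern class of $\cQ$ is given by \eqref{eq: kappa}.
\end{proof}

By Lemma \ref{lem: index}, the groups $\cM(k,l)$ stabilize in each degree as $l\to\infty$. We set
\[
\cM_k:=\varprojlim_l\cM(k,l).
\]
Then $\cM_0\supset\cM_1\supset\cdots$, with $\cM_0/\cM_k=\cM(0,k)$ and $S\cM_k=\cM_{k+1}$.

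\subsection{Vanishing of twisted symplectic homology}

\begin{proposition}\label{prop: van}
The degree one part of $\cM_0$ is a free $L$-module on one generator $\theta$, which can be chosen so that the following hold.
\begin{enumerate}
\item The module $L'\otimes_L\cM_0$ is free over $L'[\hbar,\zeta]$ with basis $\theta,x\theta,\dots,x^m\theta$.
\item There is a unique operator $R=(1-t)x^{m+1}+\sum_{j=0}^m r_jx^j$ with $R\theta=0$, where $r_j\in L[\hbar,\zeta]$ is homogeneous of degree $m+1-j$ in $\hbar,\zeta$.
\item We have $R|_{\zeta=0}=x^{m+1}(1-t)=x^{m+1}-t(x+\hbar)^{m+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Setting $\zeta=0$ in the complex amounts to forgetting the equivariance under $\phi$. We can then glue in the filling $T^*M$, over which $Y'$ extends. By Lemma \ref{lem: cpt}, the complex $C(0,l)/\zeta$ with its operator $x$ is the positive part of the $S^1$-equivariant Floer complex of $T^*M$ with coefficients in $L$.

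First set $\hbar=0$ as well, and denote the limiting cohomology by $\overline\cM$. The Viterbo isomorphism with local coefficients \cite{Ab, Ri} gives an exact sequence
\[
\to\Ho^*(\Lambda M;L)\to\Ho^*(M)\otimes L\xrightarrow{\ \delta\ }\overline\cM{}^{*+1}\to\Ho^{*+1}(\Lambda M;L)\to.
\]
That isomorphism involves a twist by $w_2(M)$, which we absorb by replacing $t$ with $-t$ if necessary. This does not affect the earlier statements. On $\overline\cM$ the operator $x$ is the cap action of $h$, so $x^{m+1}=0$ there.

The universal cover of $\Lambda M$ fibers over $M$ with fiber $\Omega M'\simeq\Omega S^{2m+1}$. Its homology therefore lies in even degrees. It has dimension one in degrees $0,2,\dots,2m-2$ and dimension two in degree $2m$. The deck transformation acts trivially on the homology of the fiber, and hence unipotently. By universal coefficients over $L$, the group $\Ho^*(\Lambda M;L)$ has the same dimensions, shifted up by one degree, and $1-t$ acts nilpotently. This is the vanishing of twisted symplectic homology. It follows that $\overline\cM$ lies in odd degrees, that $\delta$ is injective, and that $\delta$ becomes bijective over $L'$.

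By parity, the $(\hbar,\zeta)$-adic spectral sequence degenerates. So $\cM_0$ is free over $\C[\hbar,\zeta]$, and its quotients $\cM_0/\zeta$ and $\cM_0/(\hbar,\zeta)$ are the cohomologies of the corresponding quotient complexes. The module $\cM_0^1=\overline\cM{}^1$ is free over $L$ by Proposition \ref{prop: filt}, and it contains $L\,\delta(1)$ with quotient $L/(1-t)$. Thus it has a generator $\theta$ with $(1-t)\theta=\delta(1)$. We get
\[
(1-t)x^j\theta=\delta(h^j)\quad\text{in }\overline\cM,
\]
and (1) follows from the graded Nakayama lemma.

The same formula shows that $Lx^j\theta$ has codimension zero in $\overline\cM{}^{2j+1}$ for $j<m$, and codimension one for $j=m$. Hence the $L[\hbar,\zeta]$-span of $\theta,\dots,x^m\theta$ contains $(1-t)\cM_0^{2m+1}$. Since $x^{m+1}\theta\in(\hbar,\zeta)\cM_0^{2m+1}$, this proves (2).

Finally, the constant orbits in the $S^1$-equivariant complex compute $\bigoplus_{c\in\Z}\Ho^*(M)[\hbar]$, with $x=c\hbar+h$. The class $1$ on the sheet $c=0$ is killed by $x^{m+1}$. So is its image $(1-t)\theta$ in $\cM_0/\zeta$, and (3) follows from (1).
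\end{proof}

\section{Besse metrics on complex projective spaces}\label{sec: CP}

We now set $\hbar=1$, which is an exact operation on graded modules. By \eqref{eq: weyl} we may write $x=t\p_t$. Put
\[
D:=L'[\zeta]\langle x\rangle,\qquad E_k:=L'\otimes_L\cM_k/(\hbar-1),\qquad N_\ell:=\cN_\ell/(\hbar-1).
\]
By Proposition \ref{prop: van} we have $E_0=D/DR$, where $R=R(\zeta)$. By Proposition \ref{prop: filt}, the quotient $E_0/E_k$ is an iterated extension of the modules $L'\otimes_LN_\ell$ with $0<\ell\leq k$, and $\zeta-\ell$ is nilpotent on $N_\ell$.

\subsection{A hypergeometric equation}

\begin{lemma}\label{lem: hyp}
There are integers $a_0,\dots,a_m$ and $b_0,\dots,b_m$ such that
\[
R=P(x)-tQ(x),\qquad P(x)=\prod_i(x+a_i\zeta),\qquad Q(x)=\prod_j(x+1-b_j\zeta).
\]
Either all of the sums $a_i+b_j$ are nonnegative, or all are nonpositive.
\end{lemma}

\begin{proof}
Let $k\geq0$ be an integer. Since $\zeta$ is invertible on $E_0/E_k$, the map $S^k$ and the inclusion give isomorphisms
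\[
E_0/(\zeta+k)\cong E_k/\zeta\cong E_0/\zeta
\]
of modules over $L'\langle x\rangle$. The last one is generated by $(1-t)\theta$ with the single relation $x^{m+1}$. Therefore
\begin{itemize}
\item[($*$)] every solution of $R(-k)f=0$ is a polynomial in $\log t$ with coefficients in $L'$, and some solution has degree $m$ in $\log t$.
\end{itemize}
In particular $0$ and $\infty$ are regular singular points of $R(-k)$. By Fuchs' criterion, $r_j/(1-t)$ is bounded near both points when $\zeta=-k$. As this holds for all $k$, the coefficients $r_j$ contain only the powers $t^0$ and $t^1$. So $R=P-tQ$, where $P,Q\in\C[x,\zeta]$ are monic in $x$ of degree $m+1$ and have total degree $m+1$.

The roots of $P$ and $Q$ give the exponents at $0$ and $\infty$, so by ($*$) they are integers whenever $\zeta=-k$. For large $k$ they are given by Puiseux series in $k$ of at most linear growth. The second differences of such a series are integers tending to zero, so the series is an affine function of $k$ with integer coefficients. The constant terms are determined by Proposition \ref{prop: van}(3). This proves the formula for $R$.

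For the last assertion set $\zeta=-1$. Expand a solution of degree $m$ in $\log t$ as $\sum_\nu f_\nu(\log t)t^\nu$, near $0$ or near $\infty$. The polynomials $f_\nu$ satisfy
\[
P(\nu+\p)f_\nu=Q(\nu-1+\p)f_{\nu-1}.
\]
Let $p_\nu$ be the number of $i$ with $a_i=\nu$, and let $q_\nu$ be the number of $j$ with $-b_j=\nu$. Put $d_\nu=1+\deg f_\nu$, with $d_\nu=0$ if $f_\nu=0$. Then
\[
\max(d_\nu-p_\nu,0)=\max(d_{\nu-1}-q_\nu,0),
\]
and $d_\nu=m+1$ for some $\nu$.

Near $0$ we have $d_\nu=0$ for $\nu\ll0$. In order to reach $m+1=\sum p_\nu$, there can be no loss between the first and the last nonzero $p_\nu$. So no $-b_j$ lies in $(\min a_i,\max a_i]$. Near $\infty$ we have $d_\nu=0$ for $\nu\gg0$, and in the same way no $a_i$ lies in $[\min(-b_j),\max(-b_j))$. If some sum $a_i+b_j$ is negative, the first condition gives $\max(-b_j)>\max a_i$. The second then gives $\max a_i<\min(-b_j)$, so that all sums are negative.
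\end{proof}

Let $a:=\max a_i$ and $b:=\max b_j$, and let $p$ and $q$ be the multiplicities with which these maxima are attained. We write
\[
X:=x+a\zeta,\qquad Z:=x+1-b\zeta.
\]

\begin{lemma}\label{lem: finite}
Let $O$ be the local ring of $\C[\zeta]$ at $\lambda\in\C$. Let $v\neq0$ be an element of a module over $O[t^{\pm1}]\langle x\rangle$ which is killed by $R$ and by a product of factors $x-c$ with $c\in O$. Then $(a_i+b_j)\lambda$ is a positive integer for some $i,j$. If $a+b>0$ and $\lambda=1/(a+b)$, then $X^pv=Z^qv=0$.
\end{lemma}

\begin{proof}
Say that an element has \emph{weight} $c\in\C$ if it is killed by a product of linear factors congruent to $x-c$ modulo $\zeta-\lambda$. Elements of different weights are independent, and $t$ raises weights by one. A polynomial in $x,\zeta$ which is nonzero at $(c,\lambda)$ acts injectively on elements of weight $c$. By the Chinese remainder theorem, $v$ is a finite sum of elements $v_c$ of weight $c$, and $Rv=0$ means that
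\[
Pv_c=tQv_{c-1}\quad\text{for all }c.
\]
Let $c$ and $c'$ be the lowest and the highest weight occurring in one class modulo $\Z$. Then $Pv_c=0$ and $Qv_{c'}=0$. Hence $c=-a_i\lambda$ and $c'=b_j\lambda-1$ for some $i,j$, and so $(a_i+b_j)\lambda=c'-c+1$.

If $\lambda=1/(a+b)>0$, this forces $a_i=a$, $b_j=b$ and $c=c'=-a\lambda$. So $v=v_c$ and $Pv=Qv=0$. The factors of $P$ and $Q$ other than $X^p$ and $Z^q$ are nonzero at $(c,\lambda)$, which gives the second assertion.
\end{proof}

By \eqref{eq: level}, the lemma applies to the image of $\theta$ in $N_{\ell_*}$, with $\lambda=\ell_*$. This image is nonzero because it generates $L'\otimes_LN_{\ell_*}$. Together with Lemma \ref{lem: hyp} we obtain
\begin{equation}\label{eq: pos}
a_i+b_j\geq0\ \text{ for all }i,j,\qquad a+b>0,\qquad \ell_0:=\frac1{a+b}\leq\ell_*.
\end{equation}

\subsection{The periodicity map}
We next identify $S$, up to a scalar, with a classical contiguity operator. Let $e:=\min a_i$, so that $a_i-e\geq0$ and $b_j+e\geq0$, and define
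\[
U(x):=\prod_i\prod_{k=0}^{a_i-e-1}(x+a_i\zeta-k)\cdot\prod_j\prod_{k=0}^{b_j+e-1}(x+1-b_j\zeta+k).
\]
Since $a+b>0$, the polynomial $U$ is divisible by $X^p$ or by $Z^q$.

\begin{lemma}\label{lem: contig}
The elements $S\theta$ and $t^eU\theta$ of $E_0$ are linearly dependent over $\C(\zeta)$.
\end{lemma}

\begin{proof}
We first check that both are killed by $R(\zeta-1)$. For $S\theta$ this is Proposition \ref{prop: filt}(2). For the other, write $R(\zeta-1)t^e=t^e(P_1-tQ_1)$ with
\[
P_1=\prod_i(x+a_i\zeta-a_i+e),\qquad Q_1=\prod_j(x+1-b_j\zeta+b_j+e).
\]
The quotient $U_1:=UP_1/P$ is a polynomial, and $U_1(x+1)Q=UQ_1$. Hence $(P_1-tQ_1)U=U_1R$, as required.

Since $E_0$ is free over $\C[\zeta]$, it suffices to prove the dependence after setting $\zeta=\lambda$, for every irrational $\lambda$. Write $E(\lambda):=E_0/(\zeta-\lambda)$. The two elements define homomorphisms $E(\lambda-1)\to E(\lambda)$ of differential modules. The equation $R(\lambda)$ is Fuchsian, and its exponents at $t=1$ are
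\[
0,1,\dots,m-1\qquad\text{and}\qquad\lambda\sum_i(a_i+b_i)-1.
\]
By \eqref{eq: pos} the last one is not an integer. There are $m$ independent solutions holomorphic at $t=1$ \cite[Proposition 2.8]{BH}. So for both modules the local monodromy at $1$ is diagonalizable and has exactly one eigenvalue different from $1$, which is simple.

Consequently some nontrivial linear combination of the two homomorphisms vanishes on the corresponding eigenline of horizontal sections. Its image is a quotient of $E(\lambda-1)$ with trivial monodromy at $1$, and hence with cyclic monodromy group. If the image is nonzero, it has a quotient of rank one, which by regularity is isomorphic to $t^cL'$ for some $c\in\C$. The image of $\theta$ is then a nonzero solution $t^cg(t)$ of $R(\lambda-1)$ with $g\in L'$. No exponent at $1$ is a negative integer, so $g\in L$. By Lemma \ref{lem: finite}, some $(a_i+b_j)(\lambda-1)$ is a positive integer. This is impossible, so the linear combination is zero.
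\end{proof}

\subsection{Proof of Theorem \ref{thm: B}}
Theorem \ref{thm: B} is contained in the following statement.

\begin{proposition}\label{prop: short}
If the metric is not Zoll, then
\[
\Ho^*(G_{\ell_*})=\C[X,Z]/(X^p,Z^q),\qquad X=\eta+au,\quad Z=\eta-bu.
\]
\end{proposition}

\begin{proof}
Let $O$ be the local ring of $\C[\zeta]$ at $\ell_0$, and put $z:=\zeta-\ell_0$. Then $X-Z=(a+b)z$, so
\[
V:=O[x]/(X^p,Z^q)=\C[X,Z]/(X^p,Z^q).
\]
Let $D_O$, $E$ and $E'$ be the localizations of $D$, $E_0$ and $E_1$ at $\ell_0$. By \eqref{eq: pos},
\begin{equation}\label{eq: quot}
E/E'=\begin{cases}L'\otimes_LN_{\ell_*}&\text{if }\ell_0=\ell_*,\\ 0&\text{if }\ell_0<\ell_*.\end{cases}
\end{equation}

Let $K:=D_OU\theta\subset E$. By Lemma \ref{lem: finite}, the image of $\theta$ in $E/K$ is killed by $X^p$ and $Z^q$. Conversely, $R$ and $U$ lie in the left ideal generated by $X^p$ and $Z^q$. Therefore
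\[
K=D_OX^p\theta+D_OZ^q\theta,\qquad E/K\cong L'\otimes V.
\]
In particular $K\neq0$, since $E$ is free over $O$. Lemma \ref{lem: finite} also applies to the image of $\theta$ in \eqref{eq: quot}, and shows that $K\subset E'$. On the other hand $E'=D_OS\theta$. Lemma \ref{lem: contig} now gives
\[
K=z^\nu E'\quad\text{for some integer }\nu\geq0.
\]

Suppose that $\nu>0$. Then $K\subset zE$, and since $E$ has rank $m+1$, we get $\dim V/zV=m+1$. This dimension is $\min(p,q)$, so $p=q=m+1$. Now $\dim V/z^2V=2m+1<2(m+1)$, so $K\not\subset z^2E$ and $\nu=1$. In $V$ we have
\[
(X-Z)^{2m}=(-1)^m\binom{2m}{m}X^mZ^m\neq0.
\]
Thus $z^{2m}E\not\subset K$, that is, $z^{2m-1}E\not\subset E'$. By \eqref{eq: quot} and \eqref{eq: level}, we conclude that $\ell_0=\ell_*$ and that $u^{2m-1}\neq0$ in $\Ho^*(G_{\ell_*})$. So $Y_{\ell_*}$ has a component of dimension $4m-1=\dim Y$, and the metric is Zoll, contrary to the assumption.

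Hence $\nu=0$. It follows that $\ell_0=\ell_*$ and $L'\otimes V\cong L'\otimes_LN_{\ell_*}$, where $1\in V$ corresponds to the image of $\theta$. This image lies in the sum $N^c$ of the summands of $N_{\ell_*}$ with $c=-a\ell_0$. The isomorphism is therefore induced by a map $V\to N^c$, followed by the inclusion of the direct summand $L\otimes N^c\subset N_{\ell_*}$. Both must be bijective, so
\[
V\cong N^c=\Ho^*(G_{\ell_*})
\]
as modules over $\C[x,\zeta]$. On the right $x=c+\eta$ and $\zeta=\ell_0+u$, which gives $X=\eta+au$ and $Z=\eta-bu$. Since $\Ho^*(G_{\ell_*})/(X,Z)$ is one-dimensional, the ring is generated by $X$ and $Z$. Its ideal of relations is the annihilator of $V$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: A}}

\begin{lemma}\label{lem: sym}
If the metric is reversible, then $p=q$ and $\kappa=a-b$.
\end{lemma}

\begin{proof}
We restore $\hbar$, so that $R=\prod(x+a_i\zeta)-t\prod(x+\hbar-b_j\zeta)$. Since $\theta$ generates $\cM_0^1$ over $L$, the element $\sigma\theta$ is a nonzero multiple of $t^k\theta$ for some $k$. Apply $\sigma$ to $R\theta=0$ and multiply by $-t^{1-k}$. The result is
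\[
\Big(\prod_j\big(x+(k-1)\hbar+(\kappa+b_j)\zeta\big)-t\prod_i\big(x+k\hbar+(\kappa-a_i)\zeta\big)\Big)\theta=0.
\]
By the uniqueness in Proposition \ref{prop: van}, this operator is $R$. So the numbers $\kappa+b_j$ are a permutation of the numbers $a_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: A}]
Suppose that the metric is reversible and not Zoll. By Proposition \ref{prop: short} and Lemma \ref{lem: sym}, we have $\Ho^*(G_{\ell_*})=\C[X,Z]/(X^p,Z^p)$. By \eqref{eq: kappa},
\[
\iota^*X=\eta+(\kappa-a)u=Z.
\]
So $\iota^*$ permutes the basis $X^iZ^j$, $0\leq i,j<p$, and fixes exactly $p$ of its elements. The Lefschetz number of $\iota$ on the closed manifold $G_{\ell_*}$ is therefore $p\neq0$. This contradicts Lemma \ref{lem: free}.
\end{proof}

\section{Besse metrics on the three-sphere}\label{sec: S3}

In this section $M=S^3$ carries a Besse Riemannian metric, $Y\cong S^3\times S^2$, $G:=Y/S^1$, and coefficients are rational. The energy on $\Lambda M$ is Morse--Bott, and its non-constant critical manifolds are the components of the sets $Y_\ell$. We use the following result.

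\begin{theorem}[Radeschi--Wilking \cite{RW}]\label{thm: RW}
For a Besse Riemannian metric on a closed simply connected spin manifold, the negative bundles of the energy are orientable, and the energy is perfect with respect to $\Ho^*_{S^1}(\Lambda M,M;\Q)$.
\end{theorem}

\subsection{The exceptional orbits}

\begin{lemma}\label{lem: exc}
The points of $Y$ with nontrivial isotropy form disjoint closed $3$-manifolds $F_1,\dots,F_s$. Each $F_i$ has constant isotropy, of some order $k_i\geq2$, and is a circle bundle over a sphere $\Sigma_i\subset G$ with even Euler number $e_i>0$. The involution $\iota$ acts by $-1$ on $\Ho^2(G)\cong\Q^2$, and
\begin{equation}\label{eq: N}
N=2+\sum_i(k_i-1).
\end{equation}
Moreover the energy is perfect with respect to $\Ho_*(\Lambda M,M)$.
\end{lemma}

\begin{proof}
We compute $\Ho^*_{S^1}(\Lambda M,M)$ from the round metric. The $k$-fold great circles have index $4k-2$, and their quotient is $S^2\times S^2$, on which reversal of loops is antipodal in both factors. The negative bundle is the normal plane bundle tensored with a space of dimension $2k-1$, so reversal changes its orientation. Hence the cohomology lies in even degrees,
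\[
\sum_j\dim\Ho^{2j}_{S^1}(\Lambda M,M)\,z^j=\frac{z(1+z)}{1-z},
\]
and reversal acts in degree $2j$ by the scalar $(-1)^j$.

Return to the given metric. By Theorem \ref{thm: RW}, all indices are even, each $G_\ell$ has cohomology only in even degrees, and reversal acts by $(-1)^j$ on the contribution of each critical level to degree $2j$. Two components exchanged by $\iota$ would produce both signs in one degree. So every component of every $Y_\ell$ is $\iota$-invariant, and by Lemma \ref{lem: free} none is a circle. Comparing degrees $0$ and $2$ for $\ell=1$ shows that $\iota^*=-1$ on $\Ho^2(G)$. This group has dimension two by the Gysin sequence.

An isotropy group acts faithfully and unitarily on $\ker\alpha\cong\C^2$, and we have just seen that it fixes a line. All of its nontrivial subgroups therefore have the same fixed set locally. This gives the disjoint manifolds $F_i$. The surface $\Sigma_i=F_i/S^1$ has no odd cohomology, so it is a sphere, and $e_i>0$ because $F_i$ is contact. The flow and $\iota$ make $F_i$ a principal $O(2)$-bundle over $\Sigma_i/\iota=\R P^2$. The Euler class is pulled back from the twisted Euler class of this bundle, so $e_i$ is even.

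Let $A(z)$ and $B(z)$ be the sums of $z^{\mu/2}$ over the critical manifolds of dimension $3$ and $5$, respectively. Theorem \ref{thm: RW} gives $(1+z)A+(1+z)^2B=z(1+z)/(1-z)$, that is,
\begin{equation}\label{eq: series}
A+(1+z)B=\frac z{1-z}.
\end{equation}
By Lemma \ref{lem: index}, the series $(1-z^N)A$ and $(1-z^N)B$ are polynomials, whose values at $1$ are $\sum(k_i-1)$ and $1$. Multiplying \eqref{eq: series} by $1-z^N$ and setting $z=1$ yields \eqref{eq: N}.

Each $F_i$ is a rational homology sphere. By \eqref{eq: series}, the non-equivariant Morse series is
\[
(1+T^3)\big(A(T^2)+(1+T^2)B(T^2)\big)=\frac{(1+T^3)T^2}{1-T^2}.
\]
This is the Poincar\'e series of $(\Lambda M,M)=S^3\times(\Omega S^3,\mathrm{pt})$, which proves the last assertion.
\end{proof}

\begin{lemma}\label{lem: deg}
The projection $F_i\to M$ has nonzero degree.
\end{lemma}

\begin{proof}
Consider $F_i$ as a critical manifold of length $1/k_i$, and let $2j$ be its index. The groups $\Ho_{2j}(\Lambda M,M)$ and $\Ho_{2j+3}(\Lambda M,M)$ are one-dimensional, so by perfectness both appear exactly at the level of $F_i$. The cap product with the pullback of the generator of $\Ho^3(M)$ maps the second isomorphically onto the first, and it preserves the energy filtration. On the contribution of $F_i$ it is multiplication by the degree of the projection, up to sign. So this degree is nonzero.
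\end{proof}

\subsection{Proof of Theorem \ref{thm: C}}

\begin{proof}[Proof of Theorem \ref{thm: C}]
Suppose that $s\geq1$. The space $G$ is a symplectic orbifold with class $\omega=[d\alpha]$, and
\[
\omega^2>0,\qquad\omega\cdot\Sigma_i=e_i/k_i,\qquad c_1^{\mathrm{orb}}=N\omega.
\]
The last equality holds because $\det(\ker\alpha)$ is equivariantly the trivial line bundle of weight $N$. Taking fiberwise $k_i$-th powers in the normal bundles of the $\Sigma_i$ makes the underlying space of $G$ an almost complex $4$-manifold with
\[
c_1=N\omega+\sum_i(1-1/k_i)[\Sigma_i].
\]
Its Euler characteristic is $4$. The free involution $\iota$ preserves the orientation, and $\Ho^2(G/\iota)=0$. So $G$ has signature zero. Thus $b^+=b^-=1$ and $c_1^2=8$.

The adjunction formula for $\Sigma_i$, together with \eqref{eq: N}, gives
\[
\Sigma_i^2=Ne_i-2k_i\geq2(N-k_i)>0.
\]
The spheres are disjoint and $b^+=1$, so $s=1$. We drop the subscript, and we have $N=k+1$ and $\Sigma^2=(k+1)e-2k$. Put $v:=k\omega$, so that $v\cdot\Sigma=e$ and $kc_1=(k+1)v+(k-1)[\Sigma]$. Squaring the last equation gives
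\[
8k^2=(k+1)^2v^2+2(k^2-1)e+(k-1)^2\big((k+1)e-2k\big),
\]
and hence
\[
v^2=2k-e(k-1).
\]
Since $v^2>0$, $k\geq2$ and $e$ is even, we must have $e=2$. Then $v^2=v\cdot\Sigma=\Sigma^2=2$. The class $v-[\Sigma]$ has square zero and lies in the negative definite line $v^\perp$, so $[\Sigma]=k\omega$.

The class $\omega$ pulls back to zero on $Y$. Therefore $F$, the preimage of $\Sigma$, is rationally null-homologous in $Y$. This contradicts Lemma \ref{lem: deg}. So $s=0$, and the metric is Zoll.
\end{proof}

\end{document}
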